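\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{lmodern}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Nm}{\mathrm{N}}
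\newcommand{\tr}{\mathrm{tr}}
\newcommand{\half}{\tfrac12}

\title[The global theta correspondence and central values modulo squares]{On the rationality of the global theta correspondence and the square class of central $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a self-dual cohomological cuspidal representation of $\GL_{2n}$ over a totally real field. We prove that the central $L$-values of its quadratic twists with fixed behaviour at the bad places are squares of integers of the rationality field of $\pi$, up to a single period and an explicit power of the discriminant. For $n=1$ this is a theorem of Waldspurger. The result covers all odd symmetric powers of non-CM elliptic curves over $\Q$, and a variant covers modular abelian surfaces. It comes from a rationality theorem for the global theta correspondence between $\SO_{2n+1}$ and $\Mp_{2n}$ as the additive character varies.
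\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

One outcome of Waldspurger's work on the Shimura correspondence \cite{W81,W85} can be paraphrased as follows.
\begin{quote}
\textit{Once suitably normalised, the central values of the quadratic twists of a modular form are proportional to squares.}
\end{quote}
The Bloch--Kato conjecture and Flach's pairing on Tate--Shafarevich groups \cite{Fla} suggest that this should hold for every symplectic motive. Abdurrahman and Venkatesh \cite{AV} study square classes of symplectic central values over function fields, and ask for results over number fields. This is a problem of rationality: Waldspurger's square roots come from the global theta correspondence, and one must know exactly in which field they lie. Trias \cite{Tri} has found the fields of definition of the local Weil representation, and he points to the global correspondence and its periods as the next thing to understand.

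We prove a global rationality theorem for the pair $(\SO_{2n+1},\Mp_{2n})$ and deduce Waldspurger's theorem in every rank. Let $F$ be a totally real field and let $n\geq 2$. Let $\pi$ be a self-dual regular algebraic cuspidal representation of $\GL_{2n}(\A_F)$, with rationality field $\Q(\pi)$. Its parameter at a real place $v$ is
$$\bigoplus_{i=1}^n \mathrm{Ind}_{\C^\times}^{W_\R}(z/\bar z)^{a_{v,i}},\qquad a_{v,1}>\dots>a_{v,n}>0,\qquad a_{v,i}\in\half+\Z .$$
For $D\in F^\times$, let $\chi_D$ be the Hecke character of $F(\sqrt D)/F$ and let $\mathfrak f_D$ be its conductor. Put
$$\Delta(D)=(\Nm\mathfrak f_D)^{n^2/2}\prod_{v\mid\infty}|D|_v^{m_v},\qquad m_v=\sum_i a_{v,i}-\frac{n^2}{2}.$$
Let $S$ consist of the real places, the places dividing $2\,\mathrm{disc}(F)$ and the places where $\pi$ is ramified. A \textit{family} is a fibre of the map $F^\times\to\prod_{v\in S}F_v^\times/F_v^{\times2}$. There are finitely many families.

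\begin{theorem}\label{thm:main}
For every family $\cD$ there is a real number $\Omega>0$ such that, for all $D\in\cD\cap\cO_F$,
$$\Delta(D)\,L(\half,\pi\otimes\chi_D)=\Omega\cdot c(D)^2,$$
where $c(D)$ is an algebraic integer in $\Q(\pi)$.
\end{theorem}

There is no condition on the weight or the level, and no power of $2$ is left undetermined. Here are some cases with $F=\Q$ and $D$ a fundamental discriminant. The first two use the automorphy theorem of Newton and Thorne \cite{NT}. Central characters are trivial, $A$ and $f$ have no complex multiplication, and the Siegel eigenform has cuspidal transfer to $\GL_4$.

\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|c|c|}
\hline
$L$-function & $\Delta(D)$ & ring containing $c(D)$\\
\hline
$\Sym^{2n-1}A$, for an elliptic curve $A/\Q$ & $|D|^{n^2/2}$ & $\Z$\\
$\Sym^{2n-1}f$, for a newform $f$ of weight $k$ & $|D|^{(k-1)n^2/2}$ & $\cO_{\Q(f)}$\\
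spinor, genus $2$, weight $\det^k\otimes\Sym^j$, $k\geq3$ & $|D|^{k+j-1}$ & $\cO_{\Q(\pi)}$\\
\hline
\end{tabular}
\end{center}

\vspace{0.2cm}

The method also reaches an irregular weight. We call an abelian surface $A/\Q$ \textit{modular} if there is a cuspidal representation of $\GL_4(\A_\Q)$ of symplectic type whose parameter at each place is that of $H^1(A)$, unitarily normalised. Many such surfaces are provided by \cite{BCGP}.

\begin{theorem}\label{thm:surface}
Let $A/\Q$ be a modular abelian surface. Let $D$ and $D_0$ be fundamental discriminants in the same family, with $L(A\otimes\chi_{D_0},1)\neq0$. Then
$$\frac{|D|\,L(A\otimes\chi_D,1)}{|D_0|\,L(A\otimes\chi_{D_0},1)}$$
is the square of a rational number.
\end{theorem}

Let us compare with earlier work. For $n=1$, besides \cite{W81,W85}, there are the explicit formula of Kohnen and Zagier \cite{KZ} and the arithmetic refinements of Prasanna \cite{Pra}. For general $n$, the ratios of the numbers in Theorem \ref{thm:main} were known to lie in $\Q(\pi)$ by Grobner and Raghuram \cite{GR}, after Ash and Ginzburg \cite{AG}. They were known to be non-negative by Lapid and Rallis \cite{LR}. Lapid and Mao \cite{LM} and Furusawa and Morimoto \cite{FM} express central values through squared absolute values of Whittaker and Bessel periods, but these formulas do not say in which field the periods lie. For $n=2$ the Bessel periods can be read off the Fourier coefficients of holomorphic Siegel forms, and in this way \cite{FM} proves B\"ocherer's conjecture. This is the closest result to ours. It concerns a product of two twists of opposite signs, so it gives information on one of them only when the other is non-zero. To our knowledge Theorem \ref{thm:main} is new for all $n\geq3$, and for $n=2$ without such a non-vanishing assumption.

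The theorem behind these statements concerns theta lifts. We descend $\pi$ to a representation $\sigma$ of a well-chosen group $\SO(V)$ with $\dim V=2n+1$. Let $\nu$ be the spinor norm, and let $\psi$ be an additive character of $F\backslash\A_F$. We twist $\sigma$ by $\chi_D\circ\nu$ and lift it to $\Mp_{2n}$ using the character $\psi(\,\cdot\,/D)$. With explicit test functions outside $S$, this gives a map $\Theta_D$ whose source is the same for all $D$ in a family.

\begin{theorem}[Theorems \ref{thm:compare} and \ref{thm:rational}]\label{thm:theta}
Let $D$ and $D_0$ be in the same family, with $L(\half,\pi\otimes\chi_{D_0})\neq0$. Then $\Theta_{D_0}\neq0$ and $\Theta_D=\rho(D)\,\Theta_{D_0}$, where
$$\rho(D)\prod_{v\mid\infty}|D/D_0|_v^{m_v/2}\in\Q(\pi).$$
\end{theorem}

The Rallis inner product formula computes $|\rho(D)|^2$ as a ratio of central values. To find the field of $\rho(D)$, we use a Fourier coefficient of $\Theta_D$ that unfolds to a finite sum of values of forms in $\sigma$. A parity obstruction sometimes prevents $V$ from being definite. The lift is then not holomorphic, and the values in question are derivatives of modular forms at CM points.

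Several ideas are borrowed. Comparing the lifts for different $D$ is Waldspurger's idea. For $n=1$, our test function at a prime dividing $D$ is the genus character used by Kohnen \cite{Koh}, or the weight function of \cite{MRT}. The use of CM points to test the rationality of theta lifts goes back to Shimura and Harris, see \cite{Har93}. The integrality argument adapts the modular symbols of \cite{AG}. We rely on the endoscopic classification \cite{Art,Ish,GI}, whose last ingredients are supplied in \cite{AGIKMS,HD}.

Some questions remain open. We do not prove that a family contains a non-zero central value, and we do not compare the periods of different families, where Tamagawa numbers should intervene. Nor do we relate $c(D)^2$ to the order of a Tate--Shafarevich group.

\subsection*{Content of the paper}
The first part is analytic. Section \ref{sec:prelim} constructs $\sigma$ and states what we need from the theory of theta lifts. Section \ref{sec:local} contains the local computations, and Section \ref{sec:compare} defines $\rho(D)$ and computes its absolute value. The second part is arithmetic. Section \ref{sec:periods} writes $\rho(D)$ as a ratio of finite sums, and Section \ref{sec:descent} determines how $\Aut(\C)$ acts on it. Section \ref{sec:integral} bounds the denominators and completes the proof of Theorem \ref{thm:main}. Section \ref{sec:surface} treats abelian surfaces.

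\section*{Notations}

We keep $F$, $\pi$, $S$, $m_v$ and $\Delta$ as above. Write $d=[F:\Q]$, $\A=\A_F$ and $K=\Q(\pi)$, and let $S_f$ be the set of finite places in $S$. Real places are identified with embeddings of $F$. Global $L$-functions are products over the finite places. We set $\lambda_{v,i}=a_{v,i}-(n-i+\half)$, so that $m_v=\sum_i\lambda_{v,i}$.

By \cite{Clo}, $K$ is a number field and $\lambda_{\tau v}=\lambda_v$ for $\tau\in\Aut(\C/K)$. The field $K$ is real because $\pi$ is self-dual. The archimedean parameters are not orthogonal, so $\pi$ is of symplectic type \cite[Th.~1.4.2]{Art}. It is tempered at every place, by \cite{Car} and quadratic base change.

We fix a family $\cD$. If all its central values vanish there is nothing to prove, so we fix $D_0\in\cD$ with $L(\half,\pi\otimes\chi_{D_0})\neq0$. For each $D\in\cD$ we choose $t=t_D\in F_S^\times$ with $t^2=D/D_0$, positive at the real places, and we take $t_{D_0}=1$. We write $t^m=\prod_{v\mid\infty}t_v^{m_v}$. Finally, $\psi$ is the standard character of $F\backslash\A$. It has conductor $\cO_v$ for $v\notin S$.

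\part{Twisted theta lifts}

\section{Preliminaries on the theta correspondence}\label{sec:prelim}

\subsection{}\label{sec:V}
For $p+q=2n+1$, the group $\SO(p,q)$ has trivial Hasse invariant exactly when $p-q\equiv\pm1 \bmod 8$. So the compact form has invariant $(-1)^{n(n+1)/2}$, and $\SO(2n-1,2)$ has the opposite one. Hence there is a quadratic space $V$ over $F$, of dimension $2n+1$ and trivial discriminant, which is split at all finite places and is as follows at infinity.
\begin{itemize}
\item[(D)] If $dn(n+1)/2$ is even, $V$ is definite at every real place.
\item[(H)] Otherwise $d$ is odd, so $\Aut(\C/K)$ has an orbit of odd size on the real places. We fix $v_0$ in such an orbit, so that $[K\,v_0(F):K]$ is odd. Then $\SO(V_{v_0})\simeq\SO(2n-1,2)$, and $V$ is definite at the other real places.
\end{itemize}
Let $G=\SO(V)$, with spinor norm $\nu$. We abbreviate $\chi_D\circ\nu$ to $\chi_D\nu$. Fix a lattice $\Lambda\subset V$ which is self-dual outside $S$, and put $U_v=\SO(\Lambda_v)$ and $U^S=\prod_{v\notin S}U_v$. Haar measures are fixed once and for all. They give volume $1$ to $U_v$ and $\Lambda_v^n$ for $v\notin S$, and rational volume to the compact open subgroups of $G(\A_f)$.

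\subsection{}\label{sec:sigma}
Since $\pi$ is cuspidal, the multiplicity formula imposes no sign condition.

\begin{theo}[{\cite{Art,Ish}}]\label{thm:amf}
The discrete automorphic representations of $G(\A)$ that have the Satake parameters of $\pi$ almost everywhere are exactly the restricted tensor products of members of the local $L$-packets attached to the $\pi_v$. Each occurs with multiplicity one.
\end{theo}

Every automorphic Hecke eigenform on $G$ with these Satake parameters is cuspidal. Otherwise they would come from a cuspidal representation of a proper Levi subgroup. After transferring its orthogonal factor to a general linear group, we would find that $\pi$ is nearly equivalent to a non-cuspidal isobaric sum. This contradicts the theorem of Jacquet and Shalika.

We choose one such representation $\sigma=\bigotimes\sigma_v$.
\begin{itemize}
\item At a finite place, $\sigma_v$ is the unique generic member of the packet \cite[Prop.~8.3.2]{Art}, \cite{Ato}. For $v\notin S$ the packet is a singleton and $\sigma_v$ is unramified.
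\item At a definite place, $\sigma_v$ is the representation $W_{\lambda_v}$ of highest weight $\lambda_v$.
\item At $v_0$, it is the member whose restriction to the identity component is the sum of a holomorphic and an antiholomorphic discrete series.
\end{itemize}
We also write $\sigma$ for its space of smooth cusp forms. This space is stable under complex conjugation, because each $\sigma_v$ is self-dual (see \cite{MVW} for the finite places) and the multiplicity is one.

\subsection{}
Let $\omega_D$ be the Weil representation of $\Mp_{2n}\times G$ attached to $\psi(\,\cdot\,/D)$, locally or globally. It acts on Schwartz functions on $V^n$. For $x\in V^n$ put $Q(x)=\half((x_i,x_j))_{i,j}$. Let $g\in G$, let $n(b)$ be in the Siegel unipotent radical, and let $\tilde a$ be a lift of $a\in\GL_n$ to the Siegel Levi subgroup. Then
\begin{align*}
\omega_D(g)\varphi(x)&=\varphi(g^{-1}x),\\
\omega_D(n(b))\varphi(x)&=\psi(\tr(bQ(x))/D)\,\varphi(x),\\
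\omega_D(\tilde a)\varphi(x)&=\gamma(\tilde a)\,\chi_D(\det a)\,|\det a|^{n+1/2}\varphi(xa),
\end{align*}
where $\gamma(\tilde a)$ does not depend on $D$. The Weyl element of the last coordinate acts by a multiple of the Fourier transform in $x_n$. Locally,
\begin{equation}\label{eq:scale}
\varphi\mapsto\varphi(s^{-1}\,\cdot\,)\quad\text{is an isomorphism }\ \omega_D\simeq\omega_{Ds^2}.
\end{equation}

Let $v\notin S$. The group $\Sp_{2n}(\cO_v)$ is generated by the conjugates of the $n(b)$ with $b$ integral. So its inverse image in $\Mp_{2n}(F_v)$, which is a split extension, has exactly one genuine character trivial on these $n(b)$. We call the eigenvectors for this character \textit{spherical}. In an irreducible genuine representation they form a space of dimension at most one.

\subsection{}
We use the following local and global results.

\begin{theo}[{\cite{How,GT,AB,GS}}]\label{thm:howe}
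Let $\sigma'$ be an irreducible representation of $G(F_v)$. Exactly one of its two extensions to $\mathrm{O}(V_v)=G(F_v)\times\{\pm1\}$ occurs in $\omega_D$. There is a unique irreducible representation $\Pi$ of $\Mp_{2n}(F_v)$ such that $\mathrm{Hom}_{\Mp_{2n}\times G}(\omega_D\otimes\sigma',\Pi)\neq0$, and this space has dimension one.
\end{theo}

At real places this is a statement about Harish-Chandra modules.

\begin{theo}[{\cite[Th.~1.1, Rem.~1.3, Th.~1.4]{GI}, \cite{Ish}}]\label{thm:gi}
Let $L^2_\pi$ be the near equivalence class in the discrete spectrum of $\Mp_{2n}$ that has parameter $\pi$ relative to $\psi$. It is also the class that has parameter $\pi\otimes\chi_D$ relative to $\psi(\,\cdot\,/D)$. It is multiplicity-free, and the local components of its members lie in the local packets of $\pi$. If $\epsilon(\half,\pi\otimes\chi_D)=1$, it contains the tensor product of the local theta lifts of $\sigma\otimes\chi_D\nu$ with respect to $\omega_D$.
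\end{theo}

For $\varphi\in\mathcal S(V^n(\A))$ and $\phi\in\sigma$, define the twisted theta lift
$$\theta_D(\varphi,\phi)(g')=\int_{G(F)\backslash G(\A)}\ \sum_{x\in V^n}\omega_D(g',g)\varphi(x)\ \chi_D\nu(g)\,\phi(g)\,dg .$$
Let $\Pi_D$ be the representation generated by these functions.

\begin{lem}\label{lem:same}
Each $\Pi_D$ is either zero or irreducible and cuspidal. The non-zero $\Pi_D$ with $D\in\cD$ are all the same space of automorphic forms.
\end{lem}

\begin{proof}
Suppose $\sigma\otimes\chi_D\nu$ had a non-zero lift to a smaller metaplectic group. Its Satake parameters would then have an eigenvalue of absolute value $q_v^{1/2}$, contrary to temperedness. So $\Pi_D$ is cuspidal by the tower property of Rallis. If it is non-zero, it is irreducible and is the tensor product of the local lifts \cite[Cor.~7.1.3]{KR}. In particular it lies in $L^2_\pi$.

For $v\notin S$ the local packet is a singleton, because centralisers of semisimple elements of $\Sp_{2n}(\C)$ are connected. For $v\in S$ the local lift is independent of $D\in\cD$, by \eqref{eq:scale}. So the non-zero $\Pi_D$ are isomorphic, and they coincide by Theorem \ref{thm:gi}.
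\end{proof}

\subsection{}
Factor the Petersson product of $\sigma$ into local products, and put
$$Z_v(\varphi_v,\phi_v)=\int_{G(F_v)}\langle\omega_D(g)\varphi_v,\varphi_v\rangle\,\chi_D\nu(g)\,\langle\sigma_v(g)\phi_v,\phi_v\rangle\,dg .$$
This converges absolutely because $\sigma_v$ is tempered. It depends on $D$ only through $\chi_{D,v}$.

\begin{theo}[{Rallis inner product formula, \cite[\S\S8,10]{Yam}, \cite[\S\S1,11]{GQT}}]\label{thm:rallis}
At a finite place, $Z_v$ is not identically zero. If $v\notin S$, $v(D)=0$, $\varphi_v=1_{\Lambda_v^n}$ and $\phi_v$ is a $U_v$-fixed unit vector, then
$$Z_v(\varphi_v,\phi_v)=L(\half,\pi_v\otimes\chi_D)\prod_{i=1}^n\zeta_v(2i)^{-1}.$$
If $\varphi$ and $\phi$ are pure tensors satisfying these conditions outside a finite set $\Sigma\supset S$, then
$$\|\theta_D(\varphi,\phi)\|^2=C\,\frac{L^\Sigma(\half,\pi\otimes\chi_D)}{\prod_{i=1}^n\zeta_F^\Sigma(2i)}\prod_{v\in\Sigma}Z_v(\varphi_v,\phi_v).$$
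Here $C\neq0$ depends only on $V$ and the measures.
\end{theo}

Apart from the measures, $C$ is the constant in the first term identity of the Siegel--Weil formula. That constant does not involve the additive character.

The references work with $\mathrm O(V)$, and one passes to $G$ as follows (see also \cite{FM}). Let $\varepsilon_v$ be the value at $-1$ of the extension of $\sigma_v\otimes\chi_D\nu$ given by Theorem \ref{thm:howe}. Both sides depend only on the component of $\varphi_v$ of parity $\varepsilon_v$. If $\prod\varepsilon_v=1$, the extension is automorphic and the formula for $\mathrm O(V)$ applies. If $\prod\varepsilon_v=-1$, the left side vanishes. Moreover $-1\in\Sp_{2n}(F)$ then acts non-trivially on the tensor product of the local lifts, which is therefore not automorphic. So the root number is $-1$ by Theorem \ref{thm:gi}, and the right side vanishes too.

\section{Local computations}\label{sec:local}

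\subsection{}
Let $v\notin S$. Let $\varpi$ be a uniformiser, let $k$ be the residue field, of order $q$, and let $\eta$ be the quadratic character of $k^\times$. Put $\bar V=\Lambda_v/\varpi\Lambda_v$.

An \textit{isotropic frame} is an element of $\bar V^n$ that is a basis of a maximal isotropic subspace. The group $\SO(\bar V)$ acts transitively on the isotropic frames. The stabiliser of one such frame $e$ is the unipotent radical of a Siegel parabolic, which has odd order $q^{n(n+1)/2}$. So we can define $\xi:\bar V^n\to\{0,\pm1\}$ by $\xi(ge)=\eta(\nu(g))$, with $\xi=0$ off the isotropic frames. On the Levi subgroup $\GL_n(k)$ the spinor norm is the determinant. Hence
\begin{equation}\label{eq:xi}
\xi(gxa)=\eta(\nu(g))\,\eta(\det a)\,\xi(x)\qquad\text{for }g\in\SO(\bar V),\ a\in\GL_n(k).
\end{equation}

\begin{defi}
For $D\in F_v^\times$, define $\varphi_{D,v}\in\mathcal S(V_v^n)$ by
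$$\varphi_{D,v}(\varpi^jx)=\begin{cases}1_{\Lambda_v^n}(x)&\text{if }v(D)=2j,\\ 1_{\Lambda_v^n}(x)\,\xi(\bar x)&\text{if }v(D)=2j+1.\end{cases}$$
\end{defi}

By \eqref{eq:xi}, the group $U_v$ acts on $\varphi_{D,v}$ through $\chi_D\nu$.

\begin{prop}\label{prop:spherical}
The vector $\varphi_{D,v}$ is spherical in $\omega_D$.
\end{prop}

\begin{proof}
By \eqref{eq:scale} we may assume $j=0$. The case $v(D)=0$ is standard, so let $v(D)=1$. On the support of $\varphi_{D,v}$ we have $Q(x)\equiv0 \bmod\varpi$, so the integral $n(b)$ act trivially. By \eqref{eq:xi}, the lifts of $\GL_n(\cO_v)$ act by scalars. It remains to treat the Weyl element of the last coordinate. Up to a scalar, it replaces $\xi$ by its finite Fourier transform $\xi'$ in the variable $x_n$.

The group $\SO(\bar V)$ acts on $\xi'$ through $\eta\circ\nu$. Suppose $\xi'(x)\neq0$. Then $x_1,\dots,x_{n-1}$ is a basis of an isotropic subspace $I$. Also $x_n\in I^\perp$, because $\xi$ is invariant under translation of $x_n$ by $I$.

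If $x$ were not an isotropic frame, then $x_n$ would be anisotropic or would lie in $I$. In both cases $x^\perp$ would contain a non-degenerate plane. The special orthogonal group of that plane fixes $x$ and contains an element of non-square spinor norm, which would force $\xi'(x)=0$. So $\xi'$ is supported on the isotropic frames, and it is therefore a multiple of $\xi$.
\end{proof}

\begin{prop}\label{prop:zeta}
Let $\phi_v\in\sigma_v$ be a $U_v$-fixed unit vector and put $\ell=n(2n+1)$. Then
$$Z_v(\varphi_{D,v},\phi_v)=|D|_v^{\ell/2}\,q^{v(\mathfrak f_D)n^2/2}\,L(\half,\pi_v\otimes\chi_D)\prod_{i=1}^n\zeta_v(2i)^{-1}.$$
\end{prop}

\begin{proof}
Since $\ell=\dim V^n$, scaling reduces us to $j=0$. The case $v(D)=0$ is in Theorem \ref{thm:rallis}, so let $v(D)=1$.

We claim that $\langle\omega_D(g)\varphi_{D,v},\varphi_{D,v}\rangle=0$ for $g\notin U_v$. By the Cartan decomposition we may assume that $\Lambda_v=\Lambda^+\oplus\Lambda^0\oplus\Lambda^-$, where $\Lambda^\pm$ are dual isotropic summands of positive rank, orthogonal to $\Lambda^0$, and
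$$g\Lambda^+\subset\varpi\Lambda^+,\qquad g|_{\Lambda^0}=1,\qquad g^{-1}\Lambda^-\subset\varpi\Lambda^- .$$
The elements of $(\Lambda_v\cap g\Lambda_v)^n$ are the $x=gx^++x^0+x^-$ with $x^\bullet\in(\Lambda^\bullet)^n$. Modulo $\varpi$ we have $x\equiv x^0+x^-$ and $g^{-1}x\equiv x^++x^0$. So the matrix coefficient is a multiple of
$$\sum_{x^0}\Big(\sum_{x^+}\xi(x^++x^0)\Big)\Big(\sum_{x^-}\xi(x^0+x^-)\Big),$$
with all sums taken modulo $\varpi$.

Only those $x^0$ that span an isotropic subspace of $\Lambda^0/\varpi\Lambda^0$ can contribute. Such an $x^0$ has rank less than $n$, so $x^0a=x^0$ for some $a\in\GL_n(k)$ of non-square determinant. By \eqref{eq:xi}, the substitution $x^+\mapsto x^+a$ changes the sign of the first inner sum. That sum is therefore zero, which proves the claim.

It follows that $Z_v(\varphi_{D,v},\phi_v)=\|\varphi_{D,v}\|^2$. This is $q^{-\ell}$ times the number of isotropic frames. As $|\SO(\bar V)|=q^\ell\prod_i(1-q^{-2i})$, we get
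$$Z_v(\varphi_{D,v},\phi_v)=q^{-n(n+1)/2}\prod_{i=1}^n\zeta_v(2i)^{-1}.$$
Finally $-n(n+1)/2=-\ell/2+n^2/2$, and the $L$-factor is $1$ because $\chi_{D,v}$ is ramified.
\end{proof}

\subsection{}
Now let $v$ be real. We call $x\in V_v^n$ a \textit{good frame} if $x^\perp$ is definite of dimension $n+1$. Good frames form a non-empty $G(F_v)$-stable open set. The stabiliser of a good frame is a compact group $\SO(n+1)$.

At $v_0$, we call a plane \textit{special} if its orthogonal complement is definite. Since $n\geq2$, the span of a good frame contains a special plane. An oriented special plane $z$ has stabiliser $\SO(2n-1)\times\SO(2)$. The corresponding Harish-Chandra module of $\sigma_v$ is $\sigma_{v,z}\oplus\sigma_{v,\bar z}$, where $\bar z$ is $z$ with the opposite orientation. The module $\sigma_{v,z}$ is an irreducible generalised Verma module. Dropping $v$ from $\lambda_{v,i}$, we have
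\begin{equation}\label{eq:ktypes}
\sigma_{v,z}=\bigoplus_{j\geq0}\Big(\Sym^j(\C^{2n-1})\otimes W_{(\lambda_2,\dots,\lambda_n)}\Big)\boxtimes[\lambda_1+2n-1+j],
\end{equation}
where $[i]$ is the character of $\SO(2)$ of weight $i$. At a definite place we put $\sigma_{v,z}=\sigma_v$.

\begin{lem}\label{lem:sign}
Let $x$ be a good frame with stabiliser $H$. If $v=v_0$, let $z$ lie in the span of $x$.
\begin{enumerate}[label=\textup{\alph*)}]
\item The space $\sigma_{v,z}^H$ is non-zero.
\item Let $r\in G(F_v)$ satisfy $rx=-x$. Then $r$ acts on $\sigma_{v,z}^H$ by $(-1)^{m_v}$ if $V_v$ is definite, and by $(-1)^{m_v+1}$ if $v=v_0$.
\end{enumerate}
\end{lem}

\begin{proof}
a) By the branching law, a representation of $\SO(N)$ whose highest weight has at most $i$ non-zero entries has a vector fixed by $\SO(N-i)$. This settles the definite case.

At $v_0$, it is enough to see that $W'=W_{(\lambda_2,\dots,\lambda_{n-1},0)}$ occurs in \eqref{eq:ktypes}. Now $W'$ and $W_{(\lambda_2,\dots,\lambda_n)}$ have a common $\SO(2n-2)$-type, and the symmetric algebra maps onto the polynomial functions on the sphere $\SO(2n-1)/\SO(2n-2)$. We conclude by Frobenius reciprocity.

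b) Let $V'=V_v$ in the definite case and $V'=z^\perp$ at $v_0$. As a representation of $\SO(V')$, the space $W_{\lambda_v}$ embeds in the homogeneous polynomials of degree $m_v$ on $V'^n$. In the same way the $j$-th summand of \eqref{eq:ktypes} embeds in those of degree $m_v-\lambda_1+j$.

Any $n$ vectors of $x^\perp$ are fixed by a reflection of $x^\perp$. So an $H$-invariant polynomial on $V'^n$ is invariant under $\mathrm O(x^\perp)$. Since $-r|_{V'}$ lies in $\mathrm O(x^\perp)$, the element $r|_{V'}$ acts on such a polynomial by the parity of its degree. This proves the definite case. At $v_0$, the element $r$ also rotates $z$ by a half-turn, which contributes $(-1)^{\lambda_1+2n-1+j}$.
\end{proof}

\begin{lem}\label{lem:realzeta}
There are $\phi_v\in\sigma_v$ and a smooth function $\varphi_v$, compactly supported in the good frames, such that $Z_v(\varphi_v,\phi_v)\neq0$.
\end{lem}

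\begin{proof}
Fix a good frame $x$ with stabiliser $H$. For $T$ near $Q(x)$, choose $a(T)\in\GL_n(\R)$, depending smoothly on $T$, with $Q(xa(T))=T$. The map $(Hg,T)\mapsto g^{-1}xa(T)$ is an open embedding. Under it, Lebesgue measure becomes the product of the invariant measure on $H\backslash G(F_v)$ and a smooth measure in $T$.

Put $\varphi_v(g^{-1}xa(T))=\beta(g)\alpha(T)$, where $\beta\in C_c^\infty(H\backslash G(F_v))$ and $\alpha\neq0$ is a bump function. Then $Z_v(\varphi_v,\phi_v)$ is a positive multiple of
$$\Big\|\int_{G(F_v)}\beta(g)\,\chi_D\nu(g)\,\sigma_v(g)\phi_v\,dg\Big\|^2 .$$
By Lemma \ref{lem:sign} we can take $\phi_v\neq0$ fixed by $H$. The norm is then non-zero when $\beta\geq0$ is non-zero and concentrated near $H$.
\end{proof}

\section{Comparing the lifts}\label{sec:compare}

For $D\in\cD$, $\varphi\in\mathcal S(V^n(F_S))$ and $\phi\in\sigma^{U^S}$, put
$$\Theta_D(\varphi,\phi)=\theta_D\Big(\varphi(t^{-1}\,\cdot\,)\otimes\bigotimes_{v\notin S}\varphi_{D,v},\ \phi\Big).$$

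\begin{theo}\label{thm:compare}
We have $\Theta_{D_0}(\varphi,\phi)\neq0$ for some pure tensors such that $\varphi_v$ is compactly supported in the good frames at each real place. For every $D\in\cD$ there is $\rho(D)\in\C$ with $\Theta_D=\rho(D)\Theta_{D_0}$, and
$$|\rho(D)\,t^m|^2=\frac{\Delta(D)\,L(\half,\pi\otimes\chi_D)}{\Delta(D_0)\,L(\half,\pi\otimes\chi_{D_0})}.$$
\end{theo}

\begin{proof}
For $v\in S$, replacing $\varphi_v$ by $\varphi_v(t_v^{-1}\,\cdot\,)$ multiplies $Z_v$ by $|D/D_0|_v^{\ell/2}$. The $L$-factors and conductors at $S$ do not vary in $\cD$. We combine Theorem \ref{thm:rallis}, Proposition \ref{prop:zeta} and the product formula $\prod_v|D|_v=1$. For pure tensors this gives
\begin{equation}\label{eq:norm}
\|\Theta_D(\varphi,\phi)\|^2=C'\,(\Nm\mathfrak f_D)^{n^2/2}\,L(\half,\pi\otimes\chi_D)\prod_{v\in S}Z_v(\varphi_v,\phi_v),
\end{equation}
where $C'\neq0$ and the last product are independent of $D\in\cD$. The first assertion now follows from Lemma \ref{lem:realzeta} and the non-vanishing of $Z_v$ at the finite places.

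By Lemma \ref{lem:same} and Proposition \ref{prop:spherical}, every $\Theta_D$ takes values in the space of vectors of $\Pi_{D_0}$ that are spherical outside $S$. This space is an irreducible representation $\Pi_S$ of $\Mp_{2n}(F_S)$. By \eqref{eq:scale}, every $\Theta_D$ is then an element of
$$\mathrm{Hom}_{\Mp_{2n}(F_S)\times G(F_S)}\big(\omega_{D_0,S}\otimes(\sigma_S\otimes\chi_{D_0}\nu),\ \Pi_S\big).$$
By Theorem \ref{thm:howe}, $\Theta_D$ is proportional to $\Theta_{D_0}$ on the underlying Harish-Chandra modules, and hence everywhere by continuity. The absolute value of the constant is given by \eqref{eq:norm}, together with $t^{2m}=\prod_{v\mid\infty}|D/D_0|_v^{m_v}$.
\end{proof}

\part{Galois descent on the theta lifts}

\section{Periods along a definite subgroup}\label{sec:periods}

\subsection{}
A \textit{test datum} is a pair $\Phi=(\varphi_{S_f},a)$ with $\varphi_{S_f}\in\mathcal S(V^n(F_{S_f}))$ and $a\in\GL_n(\A^S)$. It determines, for each $D\in\cD$, a Schwartz function on $V^n(\A_f)$:
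$$\Phi_D(x)=\chi_D(\det a)\ \varphi_{S_f}(t^{-1}x_{S_f})\prod_{v\notin S}\varphi_{D,v}(x_va_v).$$
Let $T$ be a symmetric $n\times n$ matrix over $F$. Consider the $T$-th Fourier coefficient of $\Theta_D(\varphi_\infty\otimes\varphi_{S_f},\phi)$ at the point $\tilde a$. Up to a non-zero factor independent of $D$, it is
$$J_D=\int_{G(F)\backslash G(\A)}\ \sum_{Q(x)=DT}\varphi_\infty(t^{-1}g_\infty^{-1}x)\,\Phi_D(g_f^{-1}x)\ \chi_D\nu(g)\,\phi(g)\,dg .$$
Thus $J_D=\rho(D)J_{D_0}$.

Take the non-zero form $\Theta_{D_0}(\varphi,\phi)$ of Theorem \ref{thm:compare}. By real approximation it is non-zero at some point of $\Mp_{2n}(\A_f)$, so one of its Fourier coefficients is non-zero there. We absorb the $S_f$-component of this point into $\varphi$ and use the Iwasawa decomposition outside $S$. This gives $T$ and $\Phi$ with $J_{D_0}\neq0$.

In view of the support of $\varphi_\infty$, there is $x_0\in V^n$ with $Q(x_0)=D_0T$ which is a good frame at every real place. Acting by $\GL_n(F)$ on $x_0$, $\varphi_\infty$ and $\Phi$, we may assume that $T$ is diagonal. In case (H) we may also assume that the first two vectors of $x_0$ span a special plane at $v_0$. We now fix $T$ and $x_0$, and let $H_0$ be the stabiliser of $x_0$.

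\subsection{}
Let $D\in\cD$. The equation $Q(x)=DT$ is solved by $tx_0$ at the places of $S$, and it is solvable at the other places because $V_v$ is split. By the Hasse--Minkowski theorem it has a solution $x_D\in V^n$. By Witt's theorem its solutions form a single $G(F)$-orbit, and there is $g_D\in G(F_\infty)$ with
\begin{equation}\label{eq:gD}
x_D=t\,g_D\,x_0\quad\text{in }V^n(F_\infty).
\end{equation}
As $G(F)$ meets every component of $G(F_\infty)$, we can choose $x_D$ so that $g_D$ lies in the identity component. We take $x_{D_0}=x_0$ and $g_{D_0}=1$. The stabiliser $H_D$ of $x_D$ is a totally definite group $\SO_{n+1}$.

For $\phi\in\sigma^{U^S}$ fixed by $H_0(F_\infty)$, define
$$P_D(\Phi,\phi)=\int_{H_D(F)\backslash G(\A_f)}\Phi_D(g^{-1}x_D)\,\chi_D\nu(g)\,\phi(g_Dg)\,dg .$$
The integrand is locally constant. It is compactly supported, because the orbit of $x_D$ is closed and $H_D(F)\backslash H_D(\A_f)$ is compact. So $P_D$ is a finite linear combination of values of $\phi$. The coefficients are rational if $\varphi_{S_f}$ takes rational values.

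\begin{prop}\label{prop:period}
We have $P_D=\rho(D)P_{D_0}$, and $P_{D_0}$ is not identically zero.
\end{prop}

\begin{proof}
Let $\varphi_\infty$ be compactly supported. Unfold $J_D$ to an integral over $H_D(F)\backslash G(\A)$ and substitute $g_\infty=g_Dy$. By \eqref{eq:gD} we obtain $J_D=P_D(\Phi,\phi')$, where
$$\phi'=\int_{G(F_\infty)}\varphi_\infty(y^{-1}x_0)\,\chi_{D_0}\nu(y)\,\sigma(y)\phi\,dy .$$
This vector is fixed by $H_0(F_\infty)$ and does not depend on $D$. So $P_{D_0}\neq0$, and the identity holds for all such $\phi'$.

The function $y\mapsto\varphi_\infty(y^{-1}x_0)$ can be any element of $C_c^\infty(H_0(F_\infty)\backslash G(F_\infty))$. Hence every form in $\sigma^{U^S}$ fixed by $H_0(F_\infty)$ is a pointwise limit of such $\phi'$, and the identity holds in general.
\end{proof}

\begin{cor}\label{cor:real}
The number $\rho(D)$ is real.
\end{cor}

\begin{proof}
The functions $\varphi_{D,v}$ and $\chi_D$ are real, and $\sigma$ is stable under complex conjugation. Conjugating the identity of Proposition \ref{prop:period} therefore gives $P_D=\overline{\rho(D)}P_{D_0}$.
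\end{proof}

\begin{rem}
Suppose we are in case (D) and all $\lambda_v$ vanish. This is so for the fifth and seventh symmetric powers of an elliptic curve over $\Q$. Then $\phi$ is a function on a finite set that does not depend on $D$, and $P_D$ is a signed weighted count of the representations of $DT$ by a fixed finite collection of lattices. These counts are proportional to the square roots $c(D)$ of Theorem \ref{thm:main}.
\end{rem}

\section{Descent to the rationality field}\label{sec:descent}

\subsection{}
Let $\mathbf G=\mathrm{Res}_{F/\Q}G$. In case (H), let $\check X$ be the quadric of isotropic lines in $V\otimes_{F,v_0}\C$. Let $X\subset\check X$ be the open subset corresponding to the oriented special planes. Then $(\mathbf G,X)$ is a Shimura datum with reflex field $v_0(F)$. In case (D), let $X=\check X$ be a point.

There is an irreducible $\mathbf G_\C$-equivariant vector bundle $\mathcal J$ on $\check X$ with the following property. For $z\in X$, let $\mathcal U_z$ be the space of linear forms on the finite-order jets of $\mathcal J$ at $z$. Then $\mathcal U_z=\bigotimes_{v\mid\infty}\sigma_{v,z}$. This is the usual realisation of a generalised Verma module, and the fibre $\mathcal J_z$ is dual to its lowest piece.

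A \textit{modular form} is a family $f=(f_g)_{g\in G(\A_f)}$ of holomorphic sections of $\mathcal J$ over $X$. We require that it is right invariant under an open subgroup and that $f_{\delta g}=\delta f_g$ for $\delta\in G(F)$. For $u\in\mathcal U_z$ it defines an automorphic form
$$\phi_{u,f}(g_\infty g)=\langle g_\infty u,f_g\rangle .$$
Let $\mathcal M$ be the space of those $f$ for which these forms lie in $\sigma$. Then $\mathcal M\simeq\sigma_f$. The forms $\phi_{u,f}$ with $f\in\mathcal M$ and $u$ in $\mathcal U_z$ or $\mathcal U_{\bar z}$ span a dense subspace of $\sigma$.

\subsection{}
In case (H), let $\mathbf T\subset\mathrm{Res}_{F/\Q}\GL_n$ be the special orthogonal group of the upper left $2\times2$ block of $T$. It is the norm one torus of a CM quadratic extension $E/F$. Define $\iota_D:\mathbf T\to\mathbf G$ by requiring that $\iota_D(s)x_D=x_Ds$ and that $\iota_D(s)$ is trivial on $x_D^\perp$. Then $\nu(\iota_D(y/\bar y))=\Nm_{E/F}(y)$.

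Let $z_0\in X$ be the plane spanned by the first two vectors of $x_0$, with one of its orientations. It defines a Shimura datum $(\mathbf T,h)$. Its reflex field is $E$, embedded in $\C$ above $v_0$. By \eqref{eq:gD}, we have $\iota_D=g_D\iota_{D_0}g_D^{-1}$ over $\R$. So every $\iota_D$ is a morphism to $(\mathbf G,X)$ from this \textit{same} Shimura datum, and it sends $h$ to $g_Dz_0$. In case (D), let $\mathbf T$ be trivial, $E=\Q$ and $X=\{z_0\}$.

By Proposition \ref{prop:period} and density, we can choose the orientation of $z_0$ and data $\Phi$, $u$, $f$ such that
\begin{equation}\label{eq:nonzero}
P_{D_0}(\Phi,\phi_{u,f})\neq0 .
\end{equation}
Here $\varphi_{S_f}$ takes rational values, $f\in\mathcal M^{U^S}$, and $u\in\mathcal U_{z_0}$ is fixed by $H_0$ and is an eigenvector for $\mathbf T$.

\subsection{}
Let $\tau\in\Aut(\C/KE)$. Since $\lambda_{\tau v}=\lambda_v$, we can fix an isomorphism of equivariant bundles ${}^\tau\mathcal J\simeq\mathcal J$. This gives $\tau$-linear maps $u\mapsto{}^\tau u$ on the duals of jets, with ${}^\tau(gu)={}^\tau g\,{}^\tau u$ for $g\in\mathbf G(\C)$. The points $g_Dz_0\in\check X$ are defined over $E$, so they are fixed by $\tau$.

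For an algebraic character $\mu$ of $\mathbf T$, let $\mathcal A(\mu)$ be the space of locally constant functions on $\mathbf T(\A_f)$ that transform under $\mathbf T(\Q)$ by $\mu^{-1}$.

\begin{theo}[{\cite{Har85}, \cite[Ch.~III]{Mil}}]\label{thm:canonical}
There is a $\tau$-linear $G(\A_f)$-equivariant bijection $f\mapsto{}^\tau f$ of the space of modular forms. There are also $\tau$-linear bijections $\mathcal A(\mu)\to\mathcal A({}^\tau\mu)$, compatible with products and depending only on $(\mathbf T,h)$. They have the following properties.
\begin{enumerate}[label=\textup{\alph*)}]
\item Let $\iota:(\mathbf T,h)\to(\mathbf G,X)$ be a morphism, let $u\in\mathcal U_{\iota(h)}$ have weight $\mu$, and let $g\in G(\A_f)$. Then the conjugate of $s\mapsto\langle u,f_{\iota(s)g}\rangle$ is $s\mapsto\langle{}^\tau u,({}^\tau f)_{\iota(s)g}\rangle$.
\item In case \textup{(H)}, for trivial $\mu$, we have ${}^\tau\alpha(s)=\tau\big(\alpha(s\,(y/\bar y)^{\pm1})\big)$, where $y\in\A_{E,f}^\times$ has Artin symbol $\tau|_{E^{\mathrm{ab}}}$.
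\end{enumerate}
\end{theo}

In case (D), one just applies $\tau$ to the values of $f$. In case (H), the theorem expresses that automorphic vector bundles, their jet maps, and their pull-backs along morphisms of Shimura data are defined over reflex fields. We apply this to a jet bundle of $\mathcal J$ and to the linear form $u$ on its fibre. Holomorphic sections are algebraic by Koecher's principle, as $\dim X\geq3$. The sign in b) depends on conventions and will not matter.

\begin{lem}\label{lem:stable}
We have ${}^\tau\mathcal M=\mathcal M$.
\end{lem}

\begin{proof}
The unramified transfer from $\SO_{2n+1}$ to $\GL_{2n}$ commutes with $\Aut(\C)$. Indeed, on both sides $\tau$ replaces a Satake parameter $s_v$ by $\tau(s_v)\,\tau(\sqrt{q_v})/\sqrt{q_v}$. So ${}^\tau\mathcal M\simeq{}^\tau\sigma_f$ has the Satake parameters of $\pi$, and it consists of cusp forms by Section \ref{sec:sigma}.

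By Theorem \ref{thm:amf}, ${}^\tau\sigma_v$ lies in the packet of $\pi_v$ at each finite place. It is generic, so it is isomorphic to $\sigma_v$. At infinity, the forms in ${}^\tau\mathcal M$ generate $\sigma_\infty$ because $\mathcal U_z$ is irreducible. The lemma follows from multiplicity one.
\end{proof}

\subsection{}
We can now compute the action of $\tau$ on $\rho(D)$.

\begin{prop}\label{prop:galois}
We have $\rho(D)t^m\in KE$.
\end{prop}

\begin{proof}
Let $\Phi$, $u$, $f$ be as in \eqref{eq:nonzero}. For $s\in\mathbf T(\A_f)$ put
$$\mathbf P_D(u,f)(s)=\int_{H_D(F)\backslash G(\A_f)}\Phi_D(g^{-1}x_D)\ \chi_D\nu(\iota_D(s)g)\ \langle g_Du,f_{\iota_D(s)g}\rangle\,dg .$$
A change of variables shows that this is $P_D(\Phi^s,\phi_{u,f})$, where the test datum $\Phi^s=(\varphi_{S_f}(\,\cdot\,s_{S_f}),s^Sa)$ is independent of $D$. By Proposition \ref{prop:period},
\begin{equation}\label{eq:PP}
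\mathbf P_D(u,f)=\rho(D)\,\mathbf P_{D_0}(u,f).
\end{equation}
The same identity holds for $({}^\tau u,{}^\tau f)$. Indeed ${}^\tau f\in\mathcal M^{U^S}$ by Lemma \ref{lem:stable}, and ${}^\tau u$ is fixed by $H_0$, which is defined over $F$.

View $(t_v)_{v\mid\infty}$ as an element of $F\otimes_\Q\C$. Its square lies in $F$, so ${}^\tau t=\epsilon t$ for some signs $\epsilon=(\epsilon_v)_{v\mid\infty}$. Put $\epsilon^m=\prod\epsilon_v^{m_v}$. Since $m_{\tau v}=m_v$, we have $\tau(t^m)=\epsilon^mt^m$.

The frames $x_D$ and $x_0$ are rational. So applying $\tau$ to \eqref{eq:gD} shows that ${}^\tau g_D=g_Dr$ with $rx_0=\epsilon x_0$. Up to an element of $H_0(F\otimes\C)$, we may take $r$ to be real. Lemma \ref{lem:sign} then gives
$${}^\tau(g_Du)=\begin{cases}\epsilon^m\,g_D\,{}^\tau u&\text{in case (D),}\\ \epsilon_{v_0}\epsilon^m\,g_D\,{}^\tau u&\text{in case (H).}\end{cases}$$

In case (H), we must also conjugate the character $\chi_D\nu\circ\iota_D$. By Theorem \ref{thm:canonical} b) and class field theory, $\tau$ multiplies it by
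$$\kappa_D=\chi_D(\Nm_{E/F}y)=\tau\big(\sqrt{v_0(D)}\big)\big/\sqrt{v_0(D)} .$$
As $\tau$ fixes $v_0$, we have $\kappa_D=\epsilon_{v_0}\kappa_{D_0}$. So the two factors $\epsilon_{v_0}$ cancel. In case (D), put $\kappa_{D_0}=1$.

The integral defining $\mathbf P_D$ is a finite sum with rational weights. By Theorem \ref{thm:canonical} a), we obtain in both cases
$${}^\tau\big(\mathbf P_D(u,f)\big)=\kappa_{D_0}\,\epsilon^m\,\mathbf P_D({}^\tau u,{}^\tau f).$$
For $D=D_0$ we have $\epsilon=1$, so $\mathbf P_{D_0}({}^\tau u,{}^\tau f)\neq0$ by \eqref{eq:nonzero}. Applying $\tau$ to \eqref{eq:PP} now gives $\tau(\rho(D))=\epsilon^m\rho(D)$. Thus $\rho(D)t^m$ is fixed by $\Aut(\C/KE)$.
\end{proof}

\subsection{}
It remains to remove the auxiliary field $E$.

\begin{theo}\label{thm:rational}
The number $b(D)=\rho(D)t^m$ lies in $K$, and
$$b(D)^2=\frac{\Delta(D)\,L(\half,\pi\otimes\chi_D)}{\Delta(D_0)\,L(\half,\pi\otimes\chi_{D_0})}.$$
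\end{theo}

\begin{proof}
The formula follows from Theorem \ref{thm:compare} and Corollary \ref{cor:real}. In case (D) we have $b(D)\in K$ by Proposition \ref{prop:galois}.

In case (H) we have $b(D)\in KE\cap\R=K\,v_0(F)$. This field has odd degree over $K$, by the choice of $v_0$. So it suffices to show that $b(D)^2\in K$.

Let $\mathcal G$ denote the Gauss sum. By \cite[Th.~7.1.2]{GR}, the numbers $L(\half,\pi\otimes\chi)/\mathcal G(\chi)^n$, for quadratic $\chi$ with given signs at infinity, lie on a single $K$-line. The automorphisms of $\C$ act in the same way on $\mathcal G(\chi_D)/\mathcal G(\chi_{D_0})$ and on $\sqrt{\Nm_{F/\Q}(D/D_0)}$. Moreover $\Nm_{F/\Q}(D/D_0)$ and $\Nm\mathfrak f_D/\Nm\mathfrak f_{D_0}$ differ by a rational square. Since $n\equiv n^2\bmod2$ and $t^{2m}\in K$, we get $b(D)^2\in K$.
\end{proof}

Together with Theorem \ref{thm:compare}, this proves Theorem \ref{thm:theta}.

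\section{Integrality}\label{sec:integral}

\subsection{}
We bound the denominators of $b(D)^2$ by means of modular symbols on $G'=\GL_{2n}$, with subgroup $H'=\GL_n\times\GL_n$.

Let $\cO'$ be the ring of integers of the Galois closure of $F$. For real $v$, let $M_v$ be a $\Z$-form of the algebraic representation of $G'$ with highest weight
$$(\lambda_{v,1},\dots,\lambda_{v,n},-\lambda_{v,n},\dots,-\lambda_{v,1}).$$
It contains a non-zero $H'$-fixed vector $w_v$. Put $M=\cO'\otimes\bigotimes_vM_v$ and $w=\bigotimes_v w_v$.

Let $U'\subset G'(\widehat\cO_F)$ be open, maximal outside $S$, and small enough that its arithmetic subgroups are torsion-free modulo the centre. Let $X'$ be the locally symmetric space of $G'$ of level $U'$. The lattice $M$ defines a local system on $X'$.

Let $D\in\cD\cap\cO_F$, and let $R_D$ be the set of $v\notin S$ with $v(D)$ odd. Let $u_D\in G'(\A_f)$ have component
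$$\begin{pmatrix}1_n&\varpi_v^{-1}1_n\\0&1_n\end{pmatrix}$$
at $v\in R_D$, and component $1$ elsewhere. Let $Y_D$ be the locally symmetric space of $H'$ of level $H'(\A_f)\cap u_DU'u_D^{-1}$. At infinity we divide only by a connected maximal compact subgroup and by the connected centre of $G'$. At $v\in R_D$, the level of $Y_D$ is given by $h_1\equiv h_2 \bmod\varpi_v$. It has index $|\GL_n(k_v)|$ in $H'(\cO_v)$, where $k_v$ is the residue field.

The space $Y_D$ is an oriented manifold of dimension $e=d(n^2+n-1)$, and $\chi_D\circ\det$ is locally constant on it. Right translation by $u_D$ maps it properly to $X'$. With the coefficient $(\chi_D\circ\det)\,w$, it defines a Borel--Moore cycle $[Y_D]$ with values in $M\otimes\Q$.

\subsection{}
Since $\pi$ is symplectic, it has a Shalika model. The integral over $H'$ of a form in $\pi$ against $\chi_D\circ\det$ is the Euler product of the local integrals
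$$I_v(\mathcal W_v)=\int_{\GL_n(F_v)}\mathcal W_v\begin{pmatrix}g&0\\0&1_n\end{pmatrix}\chi_D(\det g)\,dg$$
of its Shalika functions \cite{FJ}. Each $I_v$ is a non-zero functional, and $I_v$ is the local $L$-factor at $\half$ for unramified data.

The global integral computes the value on $[Y_D]$ of a cuspidal class of degree $e$ \cite[\S6]{GR}, \cite{DJR}. For any given signs of $\chi_D$, the class can be chosen with non-zero archimedean factor \cite{Sun}. At $v\in S_f$ we choose vectors with $I_v\neq0$, shrinking $U'$ if necessary. All these choices depend only on $\cD$. We obtain a class $\Xi\in H^e_c(X',M^\vee\otimes_{\cO'}\C)$ and a constant $C''\neq0$, both independent of $D$, such that
\begin{equation}\label{eq:symbol}
\langle\Xi,[Y_D]\rangle=C''\,L(\half,\pi\otimes\chi_D)\prod_{v\in R_D}|\GL_n(k_v)|\ I_v(u_D\mathcal W_v^\circ).
\end{equation}
Here $\mathcal W^\circ_v$ is the unramified Shalika function with $\mathcal W^\circ_v(1)=1$, and $\GL_n(\cO_v)$ has volume $1$.

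\begin{prop}\label{prop:fg}
The numbers $\Delta(D)L(\half,\pi\otimes\chi_D)$, for $D\in\cD\cap\cO_F$, lie in a finitely generated subgroup of $\C$.
\end{prop}

\begin{proof}
Let $v\in R_D$. Translation by $u_D$ multiplies the integrand of $I_v$ by $\psi(\tr(g)/\varpi_v)$. The function $g\mapsto\mathcal W_v^\circ(\mathrm{diag}(g,1_n))$ is supported on integral matrices and is right invariant under $\GL_n(\cO_v)$.

If $g$ is singular modulo $\varpi_v$, then $ga\equiv g$ for some $a\in\GL_n(\cO_v)$ with $\chi_D(\det a)=-1$. So the coset of $g$ contributes zero. Hence $|\GL_n(k_v)|\,I_v(u_D\mathcal W^\circ_v)$ equals
$$\sum_{g\in\GL_n(k_v)}\chi_D(\det g)\,\psi(\tr(g)/\varpi_v)=q_v^{n(n-1)/2}\Big(\sum_{y\in k_v^\times}\chi_D(y)\,\psi(y/\varpi_v)\Big)^n,$$
by \cite{Kon}. This is $q_v^{n^2/2}$ times a fourth root of unity.

Next we check that $D^m[Y_D]$ is an integral cycle, where $D^m=\prod_{v\mid\infty}v(D)^{m_v}\in\cO'$. Let $\varpi$ be the uniformiser at a place of $R_D$. The component of $u_D$ there is $\delta^{-1}u_1\delta$, with $\delta=\mathrm{diag}(\varpi1_n,1_n)$ and $u_1$ integral. The element $\delta$ fixes each $w_v$. Its eigenvalues on $M_v$ are powers $\varpi^j$ with $|j|\leq m_v$. So $\varpi^{m_v}u_D^{-1}w_v$ is integral. As $\varpi$ divides $D$, the vector $D^mu_D^{-1}w$ lies in $M\otimes\widehat\Z$, as required.

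The class $\Xi$ is a complex linear combination of finitely many integral classes. So the numbers $\langle\Xi,D^m[Y_D]\rangle$ lie in a finitely generated group. By \eqref{eq:symbol}, they are equal to $\Delta(D)L(\half,\pi\otimes\chi_D)$ up to a fixed constant and fourth roots of unity.
\end{proof}

\subsection{}
We can now conclude.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:rational} and Proposition \ref{prop:fg}, the numbers $b(D)^2$ with $D\in\cD\cap\cO_F$ lie in a finitely generated subgroup of $K$. So there is an integer $N\geq1$ such that $c(D)=Nb(D)$ is an algebraic integer of $K$ for all these $D$. The formula holds with
$$\Omega=N^{-2}\Delta(D_0)\,L(\half,\pi\otimes\chi_{D_0}),$$
and this number is positive by \cite{LR}.
\end{proof}

\section{Abelian surfaces}\label{sec:surface}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
Let $\pi$ be the representation attached to $A$. Here $F=\Q$ and $n=2$, so we are in case (H). We have $a_1=a_2=\half$, so $\lambda=(-1,0)$ and $m=-1$. For a fundamental discriminant this gives $\Delta(D)=|D|$.

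In Sections \ref{sec:prelim} to \ref{sec:descent}, the regularity of $\pi$ was used for four things, and we check each of them.
\begin{itemize}
\item The representation $\pi$ is symplectic and tempered. It is symplectic by hypothesis. It is tempered because the Weil--Deligne representations of an abelian variety are pure.
\item The unramified components of $\pi$ are fixed by $\Aut(\C/K)$. This holds with $K=\Q$, as the Euler factors of $A$ are rational.
\item The packet at $v_0$ has a member of the form $\sigma_{v,z}\oplus\sigma_{v,\bar z}$, with $\sigma_{v,z}$ an irreducible generalised Verma module as in \eqref{eq:ktypes}. Here we take the holomorphic limit of discrete series of scalar weight $2$. It is given by \eqref{eq:ktypes} with $\lambda=(-1,0)$. The proof of Lemma \ref{lem:sign} applies unchanged.
\item The proof of Theorem \ref{thm:rational} used \cite{GR} to pass from $K\,v_0(F)$ to $K$. This step is not needed, since both fields are $\Q$.
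\end{itemize}
So the conclusion of Theorem \ref{thm:rational} holds with $K=\Q$, which is the assertion.
\end{proof}

\end{document}
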